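\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,tikz}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\ORC}{\mathsf{ORC}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\un}[1]{\langle #1\rangle}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bx}{\mathbf{x}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}

\title{Near-Optimal Range Counting Lower Bounds in Every Dimension\\ from Three-Party Tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a method for proving lower bounds on linear data structures that is not confined to one logarithmic factor. It assigns to each matrix a number, its \emph{excess}, which adds under Kronecker products and is small whenever the matrix has a fast data structure.

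With it we determine the exponent of weighted orthogonal range counting in every constant dimension $d$. Over every field, and with no restriction on coefficients, a static linear data structure with $n\,\mathrm{polylog}\,n$ space needs query time $(\log n)^{d-1-o(1)}$. A dynamic data structure in the group model with polylogarithmic amortized update time needs amortized query time $(\log n)^{d-o(1)}$. Range trees match both bounds. The previous bounds in these models did not improve beyond two dimensions.

For $d=3$ we obtain, for linear data structures and for the real RAM, the near-quadratic static bound that Weinstein and Yu proposed as a goal. That goal remains open when cells hold arbitrary nonlinear functions of the input bits. Our proof rests on one cited result, the planar case of the Flat Theorem on the asymptotic spectrum of tensors (OpenAI, 2026), and is otherwise self-contained.
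\end{abstract}

\section{Introduction}

A central aim of the theory of data structures is to explain why geometric queries become more expensive with each added dimension. The standard test case is \emph{weighted orthogonal range counting} in $d$ dimensions ($\ORC_d$), with two operations:
\begin{itemize}
\item \texttt{update($x$, $w$)}: add the point $x\in[n]^d$ with weight $w$;
\item \texttt{query($y$)}: return the total weight of the points $x$ with $x_i\le y_i$ for all $i\in[d]$.
\end{itemize}
In the static version all $n$ points are given in advance. Range trees \cite{Ben80} solve the static problem with $O(n\log^{d-1}n)$ space and $O(\log^{d-1}n)$ query time, and the dynamic problem with $O(\log^d n)$ time per operation.

These exponents are known to be optimal if subtraction is forbidden \cite{Fre81,Cha90}. With subtraction, the lower bounds stop at the plane. P\v{a}tra\c{s}cu \cite{Pat07} proved a static bound of $\Omega(\log n/\log\log n)$ and a dynamic group-model bound of $\Omega((\log n/\log\log n)^2)$. Larsen \cite{Lar12a} extended the second bound to the cell-probe model, and Weinstein and Yu \cite{WY16} made it amortized and robust to error. The stated motivation of Weinstein and Yu was the next case. They showed that a strengthening of their theorem would give an $\Omega((\log n/\log\log n)^2)$ bound for \emph{static} $\ORC_3$, beyond the logarithmic barrier for static problems.

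As far as we know, such a bound has remained open even for \emph{linear} data structures. Here the weights lie in a field, each cell stores a linear combination of the weights, and a query returns a linear combination of the cells it probes. The structure may be tailored to the point set, and preprocessing is free. We settle the exponent for this model in all dimensions.

\begin{theorem}[Static lower bound for $\ORC_d$]\label{thm:static}
Fix a field $\F$, an integer $d\ge2$, and constants $C,\delta>0$. For every sufficiently large $n$ there are a set of $n$ points in $[n]^d$ and a distribution on queries such that every linear data structure over $\F$ with at most $n\log^C n$ cells probes at least
\[(\log n)^{d-1-\delta}\]
cells in expectation.
\end{theorem}

The coefficients may be arbitrary, and the field may be finite. Since the bound holds on average over a fixed distribution, it also applies to zero-error randomized structures.

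Treating time as an extra coordinate gives the dynamic bound. It holds in the general group model, where the algorithm may depend on the whole history of operations and may reorganize itself during queries.

\begin{theorem}[Amortized lower bound for $\ORC_d$]\label{thm:dynamic}
Fix a field $\F$, an integer $d\ge1$, and constants $C,\delta>0$, and let $n$ be sufficiently large. Suppose that a deterministic data structure for $\ORC_d$ in the group model over $\F$ processes every sequence of at most $n$ updates and any number $j$ of queries in at most $n\log^Cn+j\cdot t_q$ steps. Then $t_q\ge(\log n)^{d-\delta}$.
\end{theorem}

Linearity of the query algorithm is not essential. Over the reals, neither is linearity of the cells.

\begin{proposition}[From linear to adaptive data structures]\label{prop:adaptive}
Consider a structure for the point set of Theorem~\ref{thm:static} that stores the weight vector $w$ in $s\le n\log^Cn$ cells $E_1(w),\dots,E_s(w)\in\F$. Its query algorithm is deterministic and may be adaptive and computationally unbounded. Some query makes at least $(\log n)^{d-1-\delta}$ probes if either
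\begin{enumerate}
\item every $E_c$ is $\F$-linear, or
\item $\F=\R$ and $E$ is continuously differentiable on some nonempty open set.
\end{enumerate}
The second case includes every real RAM structure built with arithmetic operations and comparisons.
\end{proposition}

These results have two limits. They do not cover the full cell-probe model, in which a cell is an arbitrary function of the input bits (see Appendix~\ref{app:challenges}). They also depend on the Flat Theorem (Theorem~\ref{thm:flat}), which comes from a recent preprint \cite{Ope26} and which we cite without proof.

\subsection{Related work and previous techniques}

The highest general static bounds come from cell sampling \cite{PTW10,Lar12b} and are logarithmic in the number of queries. The chronogram method \cite{FS89} adds one more logarithmic factor in the dynamic setting. Recent work of Ko \cite{Ko26a,Ko26b} reaches the resulting $(\log n/\log\log n)^2$ for Boolean problems, including two-dimensional range parity. None of these arguments benefits from a third dimension. Dvir, Golovnev and Weinstein \cite{DGW19} explained part of the difficulty: high enough static bounds for linear data structures imply new rigid matrices.

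\paragraph{Restricting the coefficients.}
Bounds that grow with $d$ were known under extra assumptions. Besides the semigroup bounds above, Larsen \cite{Lar14} used discrepancy to bound the product of update and query times of \emph{oblivious} dynamic structures with \emph{bounded} coefficients. Axis-parallel boxes have discrepancy $\Omega(\log^{d-1}n)$ \cite{MNT20}, so this gives a bound in every dimension. It says nothing about large coefficients, finite fields or static structures. Golovnev, Posobin, Regev and Weinstein \cite{GPRW20} proved a polynomial group-model bound at linear space, for ranges that are polygons with many sides.

\subsubsection{Spectral techniques for lower bounds}

The Flat Theorem supplies a new measure on tensors. If the parties that share a tensor are placed in the plane, there is a point of Strassen's asymptotic spectrum \cite{Str88} that charges an identity matrix between two parties in proportion to their distance. Cao, Qi and Wang \cite{CQW26} used it to prove rigidity bounds for the Walsh--Hadamard matrix. Tomar \cite{Tom26} and Ye \cite{Ye26} applied it to linear circuits. The idea of comparing such a measure with a decomposition of a Hadamard matrix belongs to this line of work, and Section~\ref{sec:thin} follows it.

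Two obstacles separate these methods from Theorem~\ref{thm:static}. First, range counting has no small hard submatrix, because any $K$ points can be handled in time $O(\log^{d-1}K)$. Second, the exponents that come out of the plane geometry are small constants, whereas we want the exact exponent $d-1$.

\subsection{Our techniques and the excess of a matrix}

We turn a matrix $M$ into a tensor shared by three parties. Two of them hold copies of the query and the third holds the data. We place the parties at the corners of a thin triangle. The \emph{excess} $\ex(M)$ is the measure of this tensor, less a baseline that depends only on the dimensions of $M$. If $M$ has $n$ columns and a data structure with space $s$ and time $t$, then
\begin{equation}\label{eq:intro}
\ex(M)\le\gamma\log t+\eta\log(s/n)+1 .
\end{equation}
Here $\eta$ measures the thickness of the triangle. The constant $\gamma$ is \emph{defined} as the supremum of $\ex(D)/\log t$ over all matrices $D$ with at most $t$ nonzero entries per row. The Flat Theorem is needed to show that $\eta/\gamma$ can be made arbitrarily small. Polylogarithmic space overhead then becomes negligible.

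We never compute $\gamma$. Instead we show that range counting is as hard as the extremal sparse matrix, whatever that matrix is. We construct an instance of $\ORC_d$ with excess $(d-1-o(1))\gamma\log\log n$, and $\gamma$ cancels in \eqref{eq:intro}. This removes the second obstacle.

For the first obstacle we replace submatrices by \emph{lifts}. In a lift, each entry of a small matrix becomes a translation of a large window in $\Z^r$. We prove that lifting loses at most an additive constant in excess, for arbitrary translations. We then realize a lift of a Kronecker power of the extremal matrix by points and boxes. The coordinates of a point are lists of Shamir shares \cite{Sha79} of its table indices. Each box sees just enough shares to reveal the indices that it needs, and the other indices only cause a translation. The construction is related to digital nets \cite{Nie87} and to P\v{a}tra\c{s}cu's encoding of butterflies by rectangles \cite{Pat11}.

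\subsection{Organization}

Section~\ref{sec:prelim} fixes the models and states the Flat Theorem. Section~\ref{sec:excess} defines excess and proves its properties. Section~\ref{sec:orc} builds the hard instance and proves Theorem~\ref{thm:static}. Theorem~\ref{thm:dynamic} and Proposition~\ref{prop:adaptive} are derived in Appendix~\ref{app:cor}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Linear Data Structures and the Group Model}

Logarithms are in base 2. A static linear problem is a matrix $M$ with a row for each query and a column for each weight. A matrix is \emph{$t$-sparse} if each row has at most $t$ nonzero entries.

\begin{definition}[Linear data structure]
A linear data structure with space $s$ for $M\in\F^{m\times n}$ is a factorization $M=DE$ with $D\in\F^{m\times s}$ and $E\in\F^{s\times n}$. The time of a query is the number of nonzero entries in its row of $D$.
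\end{definition}

In the dynamic \emph{group model} over $\F$, field elements are held in registers, which are initially zero and which the algorithm cannot inspect. An update supplies its weight in a register, and a query must leave its answer in a register. One step sets a register to $\alpha r+\alpha'r'$, where $r,r'$ are registers and $\alpha,\alpha'\in\F$. The steps may depend in any way on the coordinates in the current and earlier operations. The classical model, with integer weights, additions and subtractions, is a special case with $\F=\mathbb{Q}$.

A factorization over $\F$ is also one over its algebraic closure. In proving Theorem~\ref{thm:static} we therefore assume that $\F$ is algebraically closed.

\subsection{Tensors and Prices}

Let $S$ be a finite set of \emph{sites}. A tensor on $S$ is an element of $\bigotimes_{u\in S}V_u$, for finite-dimensional $\F$-spaces $V_u$. A tensor on a subset of $S$ is viewed as a tensor on $S$ with $V_u=\F$ at the other sites. The Kronecker product $\boxtimes$ and the direct sum $\oplus$ are taken site by site. We write $T'\le T$, and call $T'$ a \emph{restriction} of $T$, if $T'$ is obtained from $T$ by applying a linear map at each site.

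For $U\subseteq S$, the \emph{unit tensor} of size $r$ is $\un{r}_U=\sum_{i\in[r]}\bigotimes_{u\in U}e_i$. For $U=\{u,v\}$ it is a \emph{wire} of dimension $r$, written $\un{r}_{uv}$.

\begin{definition}[Spectral point]
A spectral point on $S$ is a map $\Phi$ from tensors on $S$ to $\R_{\ge0}$ that is monotone under restriction, multiplicative under $\boxtimes$, additive under $\oplus$, and has $\Phi(\un{1}_S)=1$.
\end{definition}

\begin{theorem}[Flat Theorem, planar case \cite{Ope26}]\label{thm:flat}
For every field and every finite set $S\subset\R^2$ there are a spectral point $\Phi$ on $S$ and a constant $\lambda>0$ such that $\log\Phi(\un{2}_{uv})=\lambda\|u-v\|_2$ for all distinct $u,v\in S$.
\end{theorem}

This is the two-dimensional case of \cite[Theorem 1.2]{Ope26}. We take the formulation from \cite[Fact 10.4]{Ye26}; see also \cite[Theorem 2.4]{Tom26}. Given $\Phi$ and $\lambda$, the \emph{price} of $T$ is $\pr(T)=\lambda^{-1}\log\Phi(T)$. The following facts are standard. The last is Bini's interpolation argument \cite{Bin80}.

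\begin{lemma}[Rules for prices]\label{lem:price}
\leavevmode
\begin{enumerate}
\item[(P1)] If $T'\le T$ then $\pr(T')\le\pr(T)$. Also $\pr(T\boxtimes T')=\pr(T)+\pr(T')$.
\item[(P2)] $\pr(\un{r}_{uv})=\|u-v\|_2\log r$.
\item[(P3)] $\pr(T_1+\dots+T_r)\le\max_i\pr(T_i)+\lambda^{-1}\log r$.
\item[(P4)] Let the entries of $T(z)$ be Laurent polynomials in $z$, and suppose that $\pr(T(z))\le c$ for infinitely many $z\neq0$. Then $\pr(T(1))\le c$. If the entries are polynomials, then also $\pr(T(0))\le c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(P1) is immediate. By (P1), the function $f(r)=\pr(\un{r}_U)$ is nondecreasing and satisfies $f(rr')=f(r)+f(r')$. Comparing powers of $r$ with powers of $2$ gives
\begin{equation}\label{eq:unit}
\pr(\un{r}_U)=\pr(\un{2}_U)\log r ,
\end{equation}
and (P2) follows. (P3) holds because a sum is a restriction of the direct sum.

For (P4), let $z_0$ be the point in question. The entries of $T(z)^{\boxtimes k}$ involve $O(k)$ consecutive powers of $z$. By interpolation, $T(z_0)^{\boxtimes k}$ is a linear combination of $O(k)$ tensors $T(z)^{\boxtimes k}$ with $\pr(T(z))\le c$. Hence $k\,\pr(T(z_0))\le kc+O(\log k)$. Let $k\to\infty$.
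\end{proof}

\section{Excess: A New Measure for Linear Data Structures}\label{sec:excess}

Let $0<\eps\le1$. Three sites $\Delta=(u,u',o)$ form an \emph{$\eps$-thin triangle} if
\[\|u-u'\|_2=1\qquad\text{and}\qquad\|u-o\|_2+\|u'-o\|_2\le1+2\eps^2 .\]
Adding the apex $o$ to a wire between $u$ and $u'$ costs very little. The proof of this is Strassen's degeneration of matrix multiplication \cite{Str87}.

\begin{lemma}\label{lem:eta}
For each $\eps$-thin triangle $\Delta$ there is $\eta\in[0,\eps^2]$ such that $\pr(\un{r}_\Delta)=(1+\eta)\log r$ for all $r$.
\end{lemma}

\begin{proof}
By \eqref{eq:unit} the price has this form for some $\eta$. Since $\un{r}_{uu'}\le\un{r}_\Delta$, we have $\eta\ge0$.

Put a wire of dimension $r$ on each side of $\Delta$, with indices $i,j,l\in[r]$. The total price is at most $(2+2\eps^2)\log r$. Choose $c$ so that $i+j+l=c$ has at least $r^2/3$ solutions. The integer $(i+j+l-c)^2$ is a sum of three integer-valued functions of two indices each, and every pair of indices is held by one site. So for $z\ne0$, rescaling basis vectors multiplies the term $(i,j,l)$ by $z^{(i+j+l-c)^2}$.

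At $z=0$ only the solutions of $i+j+l=c$ remain. Any two indices then determine the third, so the remaining tensor is a unit tensor. By (P4), $(1+\eta)\log(r^2/3)\le(2+2\eps^2)\log r$. Let $r\to\infty$.
\end{proof}

\begin{definition}[Excess]
Fix a price and a thin triangle $(u,u',o)$. For a nonzero $m\times n$ matrix $M$, let
\[T_M=\sum_{x,y}M[x,y]\;e_x\otimes e_x\otimes e_y,\]
with the three factors at $u,u',o$ respectively. The excess of $M$ is
\[\ex(M)=\pr(T_M)-\log m-\eta\log n .\]
The \emph{rate} of the triangle is
\[\gamma=\sup\{\ex(M)/\log t\;:\;t\ge2\text{ is an integer and }M\ne0\text{ is }t\text{-sparse}\}.\]
\end{definition}

\subsection{Efficient data structures imply small excess}

\begin{lemma}\label{lem:basic}
Let $M$ be a nonzero $m\times n$ matrix.
\begin{enumerate}
\item[(a)] $\ex(M\otimes M')=\ex(M)+\ex(M')$, and every identity matrix has excess $0$. Multiplying rows or columns by nonzero scalars does not change the excess.
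\item[(b)] If $M=DE$ and $D$ has $s$ columns, then $\ex(M)\le\ex(D)+\eta\log(s/n)$.
\item[(c)] If $M$ is $t$-sparse, then $\ex(M)\le\log t+3$. In particular, $\gamma$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $T_{M\otimes M'}=T_M\boxtimes T_{M'}$, from $T_{I_h}=\un{h}_\Delta$, and from the fact that scalings are invertible maps at $u$ and $o$. For (b), applying $E^{\top}$ at $o$ shows that $T_M\le T_D$.

For (c), let $n'=\min(n,mt)$ and $b=\lceil mt/n'\rceil\le2mt/n'$. At most $n'$ columns are nonzero. Cut the nonzero entries of each column into groups of size at most $b$, using as few groups as possible. There are at most $n'+mt/b\le2n'$ groups in total.

In $\un{2n'}_\Delta\boxtimes\un{b}_{uu'}$, the sites $u$ and $u'$ hold a group and a position in it, which identify an entry $(x,y)$. The site $o$ holds the group, which identifies $y$. Map the three basis vectors to $M[x,y]e_x$, $e_x$ and $e_y$, and map unused labels to zero. The result is $T_M$. Hence
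\[\pr(T_M)\le(1+\eta)\log(2n')+\log(2mt/n')\le\log(mt)+\eta\log n+3 .\qedhere\]
\end{proof}

\begin{lemma}[Data structures bound excess]\label{lem:ds}
Let $M$ be a nonzero $m\times n$ matrix and $t\ge2$ an integer. If $M$ has a linear data structure with space $s$ whose query time, averaged over the rows, is at most $t$, then
\[\ex(M)\le\gamma\log t+\eta\log(s/n)+1 .\]
\end{lemma}

\begin{proof}
Let $M=DE$. Split each row of $D$ that has $j$ nonzero entries into $\lceil j/t\rceil$ rows with at most $t$ nonzero entries each. This gives a $t$-sparse matrix $D'$ with at most $2m$ rows. Sending each new row to its parent row, at both $u$ and $u'$, shows that $T_D\le T_{D'}$. So
\[\pr(T_M)\le\pr(T_{D'})\le\log(2m)+\eta\log s+\gamma\log t .\qedhere\]
\end{proof}

\subsection{Thin triangles make space cheap}\label{sec:thin}

\begin{lemma}\label{lem:thin}
For every $\theta>0$ there are a set of sites, a price and a thin triangle for which $\gamma>0$ and $\eta\le\theta\gamma$.
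\end{lemma}

We will write the operator that swaps two registers as $W+R$. The term $R$ has low rank, and $W$ is assembled from six tensors $T_A$ in which $A$ has few columns. The swap costs more than $R$, which forces one of the six tensors to have large excess.

\begin{proof}
Let $H_2$ be the binary entropy function and put $\kappa=H_2(6\eps)+6\eps$. Fix $0<\eps\le1/12$ so small that $\kappa\le\min(1/24,\theta/12)$. Apply Theorem~\ref{thm:flat} to the thirteen sites
\[
a_j=(-\eps,j),\ \ b_j=(\eps,j)\ \ (0\le j\le3),\qquad o_j=(0,j-\tfrac12)\ \ (1\le j\le3),\qquad c_1=(0,1),\ \ c_2=(0,2).
\]
Since $\sqrt{1/4+\eps^2}\le1/2+\eps^2$, the six triangles $(a_{j-1},a_j,o_j)$ and $(b_{j-1},b_j,o_j)$ are $\eps$-thin.

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=0.85]
\draw (-.5,0)--(.5,3) (.5,0)--(-.5,3);
\node[left] at (-.5,0) {$a_0$}; \node[right] at (.5,0) {$b_0$};
\node[left] at (-.5,3) {$a_3$}; \node[right] at (.5,3) {$b_3$};
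\node at (0,-.6) {swap};
\begin{scope}[xshift=4cm]
\foreach \j in {0,1,2}{
\draw[fill=black!15] (-.5,\j)--(-.5,\j+1)--(0,\j+.5)--cycle;
\draw[fill=black!15] (.5,\j)--(.5,\j+1)--(0,\j+.5)--cycle;}
\node at (0,-.6) {$W$};
\end{scope}
\begin{scope}[xshift=8cm]
\draw (-.5,0)--(0,1)--(.5,0) (-.5,3)--(0,2)--(.5,3);
\draw[very thick] (0,1)--(0,2);
\node[right] at (0,1) {$c_1$}; \node[right] at (0,2) {$c_2$};
\node at (0,-.6) {$R$};
\end{scope}
\end{tikzpicture}
\caption{The three networks compared in Lemma~\ref{lem:thin}.}
\end{figure}

Let $p\in\{2,3\}$ differ from the characteristic of $\F$, and let $\omega\in\F$ be a primitive $p$-th root of unity. Let $\nu$ be large, put $m=p^\nu$, and let $V$ have the basis $\{e_x:x\in\Z_p^\nu\}$. Let $Z$ be the diagonal operator on $V\otimes V$ with entries $\omega^{x\cdot y}$. The next claim adapts the interpolation used by Alman and Williams \cite{AW17} and is proved in Appendix~\ref{app:claim}.

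\begin{claim}\label{cl:approx}
For large $\nu$ there are an $m\times m'$ matrix $A$ with $2\le m'\le m^\kappa$ and an $m'\times m'$ matrix $K$ such that $(AKA^{\top})[x,y]=\omega^{x\cdot y}$ for all but at most $2m^{2-2\eps^2}$ pairs $(x,y)$.
\end{claim}

Let $\tilde Z$ be the diagonal operator with entries $(AKA^{\top})[x,y]$. Then $Z-\tilde Z$ has rank at most $2m^{2-2\eps^2}$.

\paragraph{Decomposing the swap.}
The Fourier map $Ue_y=\sum_{y'}\omega^{y\cdot y'}e_{y'}$ is invertible. The operator $(I\otimes U^{-1})Z(I\otimes U)$ maps the basis vector $(x,y)$ to $(x,x+y)$. Conjugating on the other register gives $(x,y)\mapsto(x+y,y)$. Three such additions, each followed by negating the first register, perform a swap:
\[(x,y)\to(-x,\,x+y)\to(-y,\,x+y)\to(y,x).\]
So $\mathrm{Swap}=G_3ZG_2ZG_1ZG_0$, where each $G_j$ is a Kronecker product of two maps on $V$. Put
\[W=G_3\tilde ZG_2\tilde ZG_1\tilde ZG_0,\qquad R=\mathrm{Swap}-W .\]
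Replacing one $Z$ at a time shows that $R$ has rank at most $6m^{2-2\eps^2}$. We view these operators as tensors with inputs at $a_0,b_0$ and outputs at $a_3,b_3$.

\paragraph{Comparing prices.}
The swap is the product of wires of dimension $m$ on $a_0b_3$ and $b_0a_3$. Hence
\[\pr(\mathrm{Swap})=2\sqrt{9+4\eps^2}\,\log m\ge(6+\eps^2)\log m .\]
The operator $R$ factors through a space of dimension $\mathrm{rank}(R)$. So it is a restriction of four wires of dimension $m$, on $a_0c_1$, $b_0c_1$, $c_2a_3$ and $c_2b_3$, and one wire of dimension $\mathrm{rank}(R)$ on $c_1c_2$. Hence
\[\pr(R)\le4\sqrt{1+\eps^2}\,\log m+(2-2\eps^2)\log m+\log6\le6\log m+\log 6 .\]
The constant $\lambda$ does not depend on $\nu$. For large $\nu$, (P3) therefore gives
\[\pr(W)\ge(6+\eps^2)\log m-\lambda^{-1}.\]

Now place $T_A$ on each of the six triangles. Contracting the two factors at $o_j$ with $K$ produces $\tilde Z$, with inputs at $a_{j-1},b_{j-1}$ and outputs at $a_j,b_j$. Each $G_j$ acts separately at $a_j$ and $b_j$, and the compositions are contractions at these sites. Thus $W$ is a restriction of the product of the six tensors.

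It follows that on one of the triangles $\pr(T_A)\ge(1+\eps^2/6)\log m-\lambda^{-1}/6$. On that triangle, for large $\nu$,
\[\ex(A)\ge\eps^2\left(\tfrac16-\kappa\right)\log m-\lambda^{-1}/6\ge\tfrac{\eps^2}{12}\log m ,\]
where we used $\eta\le\eps^2$. The matrix $A$ is $m'$-sparse and $\log m'\le\kappa\log m$. So $\gamma\ge\eps^2/(12\kappa)$, and $\eta\le\eps^2\le12\kappa\gamma\le\theta\gamma$.
\end{proof}

\subsection{Lifts preserve excess}

\begin{definition}[Lift]
Let $A$ be a nonzero matrix with row set $X$ and column set $Y$. Assign a shift $v(x,y)\in\Z^r$ to each nonzero entry. Let $F,F'\subset\Z^r$ be finite and nonempty, with $|F'|\le2|F|$ and $F+v(x,y)\subseteq F'$ for every shift. The corresponding lift of $A$ is the matrix $M$ with rows $X\times F$ and columns $Y\times F'$ given by
\[M[(x,g),(y,g')]=\begin{cases}A[x,y]&\text{if }A[x,y]\neq0\text{ and }g'=g+v(x,y),\\0&\text{otherwise.}\end{cases}\]
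\end{definition}

Suitable windows always exist. If all coordinates of the shifts have absolute value at most $H$, where $H\ge1$ is an integer, take
\begin{equation}\label{eq:window}
F=[4rH]^r,\qquad F'=\{1-H,\dots,4rH+H\}^r .
\end{equation}
Then $|F'|/|F|=(1+\frac1{2r})^r<2$.

\begin{lemma}[Untwisting]\label{lem:lift}
Every lift $M$ of $A$ satisfies $\ex(M)\ge\ex(A)-3$.
\end{lemma}

\begin{proof}
Let $N=|F|$ and $N'=\lceil N/2\rceil$. Choose a homomorphism $\phi:\Z^r\to\Z$ that is injective on $F$. For all but finitely many $z\ne0$, the elements $z^{\phi(g)}$, $g\in F$, are distinct. For such $z$, the vectors $(z^{i\phi(g)})_{g\in F}$ with $0\le i\le2N'-2$ are rows of a Vandermonde matrix, so they are linearly independent. Choose dual vectors $\mu_i\in\F^F$, so that $\sum_g\mu_i(g)z^{i'\phi(g)}$ is $1$ for $i=i'$ and $0$ otherwise.

Apply the following maps to $T_M$, at $u$, $u'$ and $o$ respectively:
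\[
e_{x,g}\mapsto\sum_{i=0}^{2N'-2}\mu_i(g)\,e_{x,i},\qquad
e_{x,g}\mapsto\sum_{j=0}^{N'-1}z^{j\phi(g)}e_{x,j},\qquad
e_{y,g'}\mapsto\sum_{l=0}^{N'-1}z^{l\phi(g')}e_{y,l}.
\]
Since $g'=g+v(x,y)$, summing over $g$ gives
\[
T(z)=\sum_{A[x,y]\neq0}\ \sum_{j,l=0}^{N'-1}A[x,y]\,z^{\,l\phi(v(x,y))}\;e_{x,j+l}\otimes e_{x,j}\otimes e_{y,l}.
\]
So $T(z)\le T_M$ for infinitely many $z$, and (P4) gives $\pr(T(1))\le\pr(T_M)$.

At $z=1$ the shifts disappear, and $T(1)=T_A\boxtimes\sum_{j,l}e_{j+l}\otimes e_j\otimes e_l$. The second factor is the trilinear form $(\psi,f,f')\mapsto\psi(ff')$, where $f,f'$ are polynomials of degree less than $N'$ and $\psi$ is a linear functional. Fix $N'$ distinct points of $\F$. Write $f$ and $f'$ in the Lagrange basis for these points, and restrict $\psi$ to combinations of the evaluations at them. This yields $\un{N'}_\Delta$. Therefore
\[\pr(T_M)\ge\pr(T_A)+(1+\eta)(\log N-1).\]
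Finally, $M$ has $N$ times as many rows as $A$ and at most $2N$ times as many columns. So $\ex(M)\ge\ex(A)-1-2\eta$.
\end{proof}

\section{The Static Complexity of $\ORC_d$}\label{sec:orc}

\paragraph{Plan.}
We first show that the rate $\gamma$ is nearly attained by a sum of table lookups (Section~\ref{sec:lookup}). We then realize a lift of a Kronecker power of this matrix by points and boxes (Section~\ref{sec:boxes}). Comparing its excess with Lemma~\ref{lem:ds} proves the theorem (Section~\ref{sec:proof}).

\paragraph{Lookup matrices and stabbing matrices.}
A \emph{lookup matrix} $L$ with $t$ tables of size $B$ is given by a finite set $X$ and functions $f_0,\dots,f_{t-1}:X\to[B]$. Its rows are indexed by $X$ and its columns by $\{0,\dots,t-1\}\times[B]$. The entry $L[x,(a,c)]$ is $1$ if $f_a(x)=c$ and $0$ otherwise.

A $0/1$ matrix is a \emph{$d$-dimensional stabbing matrix} if it is the incidence matrix of points in $\Z^d$ (the rows) and axis-parallel boxes (the columns).

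\subsection{Lookup matrices are extremal}\label{sec:lookup}

\begin{lemma}\label{lem:lookup}
Suppose that $\gamma>0$ and $\eta\le\theta\gamma$, where $0<\theta<1/3$. Then for arbitrarily large $t$ there is a lookup matrix $L$ with $t$ tables and $\ex(L)\ge(1-3\theta)\gamma\log t$.
\end{lemma}

\begin{proof}
By the definition of $\gamma$, for some $t\ge2$ there is a $t$-sparse matrix $A$ with $\ex(A)\ge(1-\theta)\gamma\log t$. This property survives replacing $A$ by $A^{\otimes j}$ and $t$ by $t^j$. So we may take $t$ as large as we wish, and in particular assume that $\theta\gamma\log t\ge4$.

Next we remove the coefficients. Let $r$ be the number of nonzero entries of $A$, and let the shifts $v(x,y)$ be the $r$ standard basis vectors of $\Z^r$. Define a homomorphism $\chi:\Z^r\to\F^{*}$ by $\chi(v(x,y))=A[x,y]$. In a lift with these shifts, multiply row $(x,g)$ by $\chi(g)$ and column $(y,g')$ by $\chi(g')^{-1}$. Every nonzero entry becomes $1$. By Lemmas~\ref{lem:basic}(a) and~\ref{lem:lift}, we obtain a $t$-sparse $0/1$ matrix $A'$ with $\ex(A')\ge\ex(A)-3$.

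Let $A'$ have $n'$ columns and put $B=n'+1$. For each row $x$ of $A'$, let $f_0(x),\dots,f_{t-1}(x)$ list its nonzero columns, padded with the symbol $B$. Let $L$ be the resulting lookup matrix. Then $A'=LE$, where $E$ copies the input into every table and puts $0$ in position $B$. The matrix $L$ has $tB\le2tn'$ columns, so Lemma~\ref{lem:basic}(b) gives
\[\ex(L)\ge\ex(A')-\eta\log(2t)\ge(1-\theta)\gamma\log t-4-\eta\log t\ge(1-3\theta)\gamma\log t .\qedhere\]
\end{proof}

\subsection{Simulating table lookups by boxes}\label{sec:boxes}

\begin{lemma}[Simulation]\label{lem:boxes}
Let $d\ge2$, let $L$ be a lookup matrix with $t\ge2$ tables of size $B$, and put $q=(d-1)(t-1)+1$. For every $k\ge1$, some lift $M_k$ of $L^{\otimes(d-1)k}$ is a $d$-dimensional stabbing matrix whose number of columns $n_k$ satisfies
\[\log n_k\le c_0k^2q^k .\]
Here $c_0$ depends only on $d$, $t$ and $B$.
\end{lemma}

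\begin{proof}
Index the Kronecker factors by $(i,j)\in[d-1]\times[k]$. A row of $L^{\otimes(d-1)k}$ is a tuple $\bx=(x_{ij})$. A column consists of a \emph{shape} $\ba=(a_{ij})$, with $0\le a_{ij}<t$, and a tuple $(c_{ij})$ of elements of $[B]$. The entry is $1$ exactly when $f_{a_{ij}}(x_{ij})=c_{ij}$ for all $i$ and $j$.

\paragraph{Shapes and polynomials.}
For a shape $\ba$, put $a_{dj}=q-1-\sum_{i<d}a_{ij}$, which lies in $\{0,\dots,q-1\}$. For $i\in[d]$, let $\ell_i(\ba)$ be the integer with base-$q$ digits $a_{i1},\dots,a_{ik}$, most significant first.

Each axis $i\in[d]$ gets its own list of evaluation points. If $0\le\ell<q^k$ has digits $e_1,\dots,e_k$, let
\[\pi_i(\ell)=\big((i-1)q+e_1,\ \dots,\ (i-1)q+e_k\big)\in\Z^k .\]
Let $\mathcal{P}$ be the space of polynomials in $Y_1,\dots,Y_k$ with rational coefficients and degree less than $q$ in each variable. These polynomials only serve to label rows and columns, and are unrelated to $\F$. Call $Y^{*}=\prod_jY_j^{q-1}$ the \emph{top monomial}, and define
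\[Q_\ba=\prod_{j=1}^k\ \prod_{i=1}^d\ \prod_{e=0}^{a_{ij}-1}\big(Y_j-(i-1)q-e\big).\]
Since $\sum_{i\le d}a_{ij}=q-1$ for every $j$, we have $Q_\ba\in\mathcal{P}$, with top coefficient $1$. Its coefficients are integers of absolute value at most $(dq)^{qk}$.

\begin{claim}\label{cl:kernel}
A polynomial $P\in\mathcal{P}$ vanishes at $\pi_i(\ell)$ for all $i\in[d]$ and all $\ell<\ell_i(\ba)$ if and only if it is a scalar multiple of $Q_\ba$. Moreover, $Q_\ba(\pi_i(\ell_i(\ba)))\neq0$ for every $i\in[d]$.
\end{claim}

\begin{proof}
If $\ell<\ell_i(\ba)$, then some digit $e_j$ of $\ell$ is smaller than $a_{ij}$, so a factor of $Q_\ba$ vanishes at $\pi_i(\ell)$. At $\pi_i(\ell_i(\ba))$ the variable $Y_j$ equals $(i-1)q+a_{ij}$. This is not a root of any factor, because different axes use disjoint ranges of integers.

For the remaining direction we use induction on $k$. The case $k=0$ is trivial. Let $P$ vanish at the stated points. For each $i$ and each $e<a_{i1}$, the restriction of $P$ to $Y_1=(i-1)q+e$ vanishes on a full grid of side $q$, so it is zero. This gives $q-1$ distinct values of $Y_1$. Hence $P=Q'(Y_1)P'(Y_2,\dots,Y_k)$, where $Q'$ is the product of the factors of $Q_\ba$ with $j=1$.

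The polynomial $Q'$ is nonzero at $(i-1)q+a_{i1}$. So the points whose first digit is $a_{i1}$ show that $P'$ satisfies the hypothesis for the last $k-1$ digits. By induction, $P'$ is a scalar multiple of the product of the other factors.
\end{proof}

\paragraph{The lift.}
A \emph{block} is a triple $\beta=(i,j,a)$ with $i\in[d-1]$, $j\in[k]$ and $0\le a<t$. Its \emph{secret} in row $\bx$ is the integer $\sigma_\beta(\bx)=f_a(x_{ij})$. The block is \emph{open} for the shape $\ba$ if $a_{ij}=a$. Thus a column of shape $\ba$ specifies exactly the secrets of the open blocks.

Let $r=(d-1)kt(q^k-1)$. Identify $\Z^r$ with the set of tuples $g=(g_\beta)$ that contain, for each block, an integer polynomial in $\mathcal{P}$ with top coefficient zero. To a nonzero entry in row $\bx$ and in a column of shape $\ba$, assign the shift
\[v(\bx,\ba)_\beta=\sigma_\beta(\bx)\,(Y^{*}-Q_\ba).\]
Its coordinates are bounded by $H=B(dq)^{qk}$. Let $M_k$ be the lift with the windows \eqref{eq:window}. Then
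\[\log n_k\le(d-1)k\log(tB)+1+r\log(4rH)=O(k^2q^k).\]

Associate with the row $(\bx,g)$ of $M_k$ the polynomials $P_\beta=g_\beta+\sigma_\beta(\bx)Y^{*}$. Note that
\[g_\beta+v(\bx,\ba)_\beta=P_\beta-\sigma_\beta(\bx)Q_\ba .\]
Define the \emph{$\ba$-label} of the row to be the secrets of its open blocks, together with the polynomials $P_\beta-\sigma_\beta(\bx)Q_\ba$ for all blocks. By the definition of a lift, each column of shape $\ba$ is the indicator of the rows with one given $\ba$-label.

\paragraph{The coordinates.}
For an axis $i\in[d]$ and $0\le\ell<q^k$, the \emph{view} $V_i(\ell)$ of a row consists of
\begin{itemize}
\item the values $P_\beta(\pi_i(\ell'))$ for all blocks $\beta$ and all $\ell'<\ell$, and
\item the value $P_\beta(\pi_i(\ell))$ for each block $\beta=(i,j,a)$ such that the $j$-th digit of $\ell$ is $a$.
\end{itemize}
The second item is empty for $i=d$. The view $V_i(\ell)$ determines $V_i(\ell')$ for every $\ell'<\ell$.

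Sort the rows lexicographically by $(V_i(0),V_i(1),\dots)$, and let the $i$-th coordinate of a row be its position in this order. The rows with a given value of $V_i(\ell)$ are then consecutive on axis $i$. So the rows with given views $V_1(\ell_1(\ba)),\dots,V_d(\ell_d(\ba))$ are exactly the rows that lie in some box.

It remains to show that two rows have the same $d$ views if and only if they have the same $\ba$-label. Let their polynomials be $P_\beta,P'_\beta$ and their secrets $\sigma_\beta,\sigma'_\beta$. By Claim~\ref{cl:kernel}, the views agree in their first items if and only if each $P_\beta-P'_\beta$ is a scalar multiple of $Q_\ba$. Comparing top coefficients, this says that
\[P_\beta-P'_\beta=(\sigma_\beta-\sigma'_\beta)\,Q_\ba\qquad\text{for every block }\beta .\]
The second items evaluate precisely the open blocks, at points where $Q_\ba\ne0$. Given the displayed identities, they agree if and only if $\sigma_\beta=\sigma'_\beta$ for every open block. Together these conditions say that the $\ba$-labels are equal.

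Hence every nonzero column of $M_k$ is the indicator of a box. A zero column is represented by a box that contains no row.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:static}}\label{sec:proof}

\begin{proof}
We may assume that $\delta<1$. Put $\theta=\delta/(10d+2C)$. By Lemma~\ref{lem:thin}, fix a price and a triangle with $\gamma>0$ and $\eta\le\theta\gamma$. By Lemma~\ref{lem:lookup}, fix a lookup matrix $L$ with $t\ge d^{1/\theta}$ tables and $\ex(L)\ge(1-3\theta)\gamma\log t$. Let $q$ and $c_0$ be as in Lemma~\ref{lem:boxes}, so that $q\le dt\le t^{1+\theta}$. None of these choices depends on $n$.

\paragraph{The hard instance.}
Let $k$ be the largest integer with $c_0k^2q^k+d\le\log n$. Then $\log\log n\le k\log q+O(\log k)$. So for large $n$,
\[k\log t\ge(1-2\theta)\log\log n .\]
Let $h=\lfloor n/(2^dn_k)\rfloor\ge1$ and $M=I_h\otimes M_k$. Placing $h$ copies of the configuration far apart shows that $M$ is a stabbing matrix. Its number of columns $n_M$ lies between $n/2^{d+1}$ and $n/2^d$. By Lemmas~\ref{lem:basic}(a) and~\ref{lem:lift},
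\begin{equation}\label{eq:lower}
\ex(M)\ge(d-1)k\cdot\ex(L)-3\ge(d-1)(1-5\theta)\,\gamma\log\log n-3 .
\end{equation}

The indicator of a box in $\Z^d$ is a signed sum of $2^d$ dominance indicators:
\[\mathbf{1}\Big[y\in\prod_i[\alpha_i,\alpha'_i]\Big]=\prod_i\big(\mathbf{1}[\alpha_i\le y_i]-\mathbf{1}[\alpha'_i+1\le y_i]\big).\]
Take as the point set all the corners that arise in this way from the columns of $M$, padded to exactly $n$ points. Take as the query a uniformly random row of $M$.

On each axis, replace the coordinates of the points by their ranks, breaking ties arbitrarily. Replace each coordinate of a query by the number of points whose coordinate is at most that value. This preserves dominance. It puts the points in $[n]^d$, with distinct coordinates on every axis.

\paragraph{The lower bound.}
Consider a linear data structure for this point set, with space $s\le n\log^Cn$ and expected query time $\tau$. The weights of the corners are linear functions of the weights of the boxes. So the structure yields one for $M$, with the same space and the same average time. Lemma~\ref{lem:ds} gives
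\begin{equation}\label{eq:upper}
\ex(M)\le\gamma\log(\tau+2)+\theta\gamma\,(C\log\log n+d+1)+1 .
\end{equation}
Combine \eqref{eq:lower} and \eqref{eq:upper} and divide by the constant $\gamma$:
\[\log(\tau+2)\ge\big(d-1-(5d+C)\theta\big)\log\log n-O(1)=(d-1-\delta/2)\log\log n-O(1).\]
For large $n$ it follows that $\tau\ge(\log n)^{d-1-\delta}$.
\end{proof}

\appendix

\section{Proofs of Theorem~\ref{thm:dynamic} and Proposition~\ref{prop:adaptive}}\label{app:cor}

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}]
We may assume that $t_q\ge1$. Take the point set of Theorem~\ref{thm:static} in dimension $d+1$, with constants $C+1$ and $\delta/2$. Its last coordinates are $1,\dots,n$.

Run the dynamic structure for $n$ rounds. In round $i$, insert the projection to $[n]^d$ of the point whose last coordinate is $i$. Then, as long as some query would take more than $2t_q$ steps, ask such a query. If $j$ queries have been asked so far, then $2t_qj\le n\log^Cn+jt_q$, and so $jt_q\le n\log^Cn$. Hence every round ends, and the whole run takes at most $2n\log^Cn$ steps.

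The run does not depend on the weights, so each value it computes is a fixed linear form in them. Store the $n$ weights and the results of all the steps as the cells of a static structure. There are at most $n\log^{C+1}n$ cells.

The static query $(y,i)$ has the same answer as the dynamic query $y$ at the end of round $i$. At that moment the query takes at most $2t_q$ steps. So its answer is a linear combination of at most $4t_q+1$ registers, each of which holds zero or a stored cell. Theorem~\ref{thm:static} gives $4t_q+1\ge(\log n)^{d-\delta/2}$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:adaptive}]
In each case we find a linear data structure with no more space and no more probes. For $J\subseteq[s]$, let $E_J$ be the tuple of cells indexed by $J$.

In the first case, run a query on $w=0$ and let $J$ be the set of cells it probes. Every $w\in\ker E_J$ produces the same run, and so has answer $0$. The query is therefore a linear combination of the forms $E_c$, $c\in J$.

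In the second case, choose $w_0$ in the open set so as to maximize $\sum_J\mathrm{rank}\,E'_J(w_0)$, where $E'_J$ is the derivative of $E_J$. Rank is lower semicontinuous, so each of these ranks is constant near $w_0$. Run a query on $w_0$ and let $J$ be the set of cells it probes. By the constant rank theorem, the level set of $E_J$ through $w_0$ is locally a manifold with tangent space $\ker E'_J(w_0)$. The answer is constant on this level set, so as a linear form it vanishes on that kernel. It is therefore a linear combination of the forms $E'_c(w_0)$, $c\in J$, which we take as the new cells.

Finally, a real RAM preprocessing algorithm has countably many computation paths. The inputs that follow one path form a semialgebraic set, on which every cell is a rational function of $w$. By Baire's theorem, one of these sets has nonempty interior.
\end{proof}

\subsection{Challenges in improving Theorem~\ref{thm:static}}\label{app:challenges}

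The main question left open is the full cell-probe model. Lemma~\ref{lem:ds} uses the fact that an answer is a \emph{sum} of $t$ lookups, which costs about $\log t$ in price. A nonlinear query algorithm can multiply its lookups. The natural bound on the price then grows linearly in $t$ and is too weak. Over the reals, differentiation restores linearity, but we know no substitute for words of bounded length.

The proof is also ineffective. It gives no bound on the size of the nearly extremal matrix in Lemma~\ref{lem:lookup}. So it gives no explicit rate for the $o(1)$ in the exponent, and the field must be fixed before $n$ grows. An explicit extremal family would be a natural first step towards the sharp bound $(\log n/\log(2s/n))^{d-1}$ known for semigroups.

\section{Proof of Claim~\ref{cl:approx}}\label{app:claim}

\begin{proof}
For $x,y\in\Z_p^\nu$, let $z_j\in\{0,\dots,p-1\}$ be the residue of $x_jy_j$, and let $\sigma=\sum_jz_j$ as an integer. Then $\omega^{x\cdot y}=\omega^\sigma$. For uniform $x$ and $y$, the $z_j$ are independent and lie in $[0,2]$. Hoeffding's inequality gives
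\[\Pr\big[\,|\sigma-\mathbb{E}\sigma|>3\eps\nu\,\big]\le2e^{-4.5\eps^2\nu}\le2m^{-2\eps^2}.\]
Let $\sigma_0=\lceil\mathbb{E}\sigma-3\eps\nu\rceil$ and $b=\lfloor6\eps\nu\rfloor$, and define
\[\tilde z(x,y)=\omega^{\sigma_0}\sum_{i=0}^b(\omega-1)^i\binom{\sigma-\sigma_0}{i}.\]
Here $\binom{e}{i}$ is the coefficient of $Y^i$ in $(1+Y)^e$, which is an integer for every $e\in\Z$. If $|\sigma-\mathbb{E}\sigma|\le3\eps\nu$, then $0\le\sigma-\sigma_0\le b$, and the binomial theorem gives $\tilde z(x,y)=\omega^\sigma$. This covers all but at most $2m^{2-2\eps^2}$ pairs.

Now expand $(1+Y)^{\sigma-\sigma_0}=(1+Y)^{-\sigma_0}\prod_j(1+Y)^{z_j}$. The coefficient of $Y^i$ is an integer combination of products $\prod_j\binom{z_j}{i_j}$ with $\sum_ji_j\le i$. For $i\le b$, each such product depends on at most $b$ coordinates. Hence
\[\tilde z(x,y)=\sum_{J\subseteq[\nu],\ |J|=b}K_J[x_J,y_J]\]
for some $p^b\times p^b$ matrices $K_J$.

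Let the columns of $A$ be the pairs $(J,\alpha)$ with $|J|=b$ and $\alpha\in\Z_p^J$, and put $A[x,(J,\alpha)]=\mathbf{1}[x_J=\alpha]$. Let $K$ be block diagonal with blocks $K_J$. Then $(AKA^{\top})[x,y]=\tilde z(x,y)$. The number of columns is
\[m'=\binom{\nu}{b}p^b\le2^{H_2(6\eps)\nu}p^{6\eps\nu}\le m^\kappa ,\]
and $m'\ge2$ as soon as $b\ge1$.
\end{proof}

\end{document}
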